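\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{corD}{Corollary D}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ee}{\mathbf e}
\newcommand{\cL}{\mathcal L}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\area}{Area}

\title[The asymptotic Plateau problem for translating disks]{The asymptotic Plateau problem\\ for simply connected collapsed translators}
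\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the asymptotic Plateau problem, in multiplicity one, for simply connected embedded translating solitons of finite entropy in slabs of $\R^3$. Two or more distinct parallel planes form the limit of such a soliton as $t\to-\infty$ if and only if the two outermost gaps between them are at least $\pi$. There is no condition on the number of planes or on the inner gaps.

We also show that the planes determine the rest of the asymptotic structure, up to a reflection: all the wings, their slopes, and the limit as $t\to+\infty$. Each plane inside the slab cuts the soliton transversally in a single curve. No convexity, graphicality, stability or symmetry is assumed. The solitons are constructed by a parity argument for minimal disks in a doubled version of Ilmanen's metric.
\end{abstract}

\maketitle
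\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A central problem about translating solitons of the mean curvature flow is to decide which behaviors at infinity they can have. A surface $\Sigma\subset\R^3$ is a \emph{translator} if $\vec H=\ee_3^\perp$, so that $\Sigma+t\ee_3$ moves by mean curvature. It is \emph{collapsed} if it lies in a slab. We use coordinates $(x,y,z)$ in which $x$ is bounded on the slab.

Gama, Mart\'in and M\o ller \cite{GMM1,GMM2} proved that a complete embedded collapsed translator of finite genus and finite entropy $\lambda$ has well-defined data at infinity. As $t\to-\infty$ the flow converges to $\lambda$ planes $\{x=a_i\}$, its \emph{backward limit}. The corresponding \emph{sheets} of $\Sigma$ are joined to one another by grim reaper wings, and by lower sheets which produce the \emph{forward limit} as $t\to+\infty$. Their theory leaves open which data occur.

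We answer this question, for every entropy, when $\Sigma$ is simply connected and the backward limit has multiplicity one. By a \emph{translating disk} we mean a complete, properly embedded, simply connected, collapsed translator of finite entropy.

\begin{thmA}[Asymptotic Plateau problem]
Let $\lambda\ge2$ and $a_1<\dots<a_\lambda$. There is a translating disk whose backward limit consists of the planes $\{x=a_i\}$, each with multiplicity one, if and only if
\[
a_2-a_1\ge\pi\qquad\text{and}\qquad a_\lambda-a_{\lambda-1}\ge\pi .
\]
\end{thmA}

We call the interval $(a_j,a_{j+1})$ \emph{gap $j$}, and write $d_j$ for its length and $m_j$ for its midpoint. The gap is \emph{wide} if $d_j\ge\pi$ and \emph{narrow} otherwise. The second theorem says that the wings cannot be prescribed separately, because the planes determine them. Slopes of wings are measured going outwards.

\begin{thmB}[Structure of translating disks]
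Let $\Sigma$ be a translating disk whose backward limit consists of planes $a_1<\dots<a_\lambda$ of multiplicity one, with $\lambda\ge3$. Then the gaps $1$ and $\lambda-1$ are wide. Let $n_1<\dots<n_\mu$ be the narrow gaps, and put $n_0=1$ and $n_{\mu+1}=\lambda-1$.
\begin{enumerate}[\upshape(i)]
\item For each wide gap $j$, the sheets $j$ and $j+1$ are joined by exactly one grim reaper wing, of slope $+\sqrt{(d_j/\pi)^2-1}$. As $j$ runs through the wide gaps, these wings alternate between left and right.
\item For $0\le r\le\mu$, the sheets $n_r$ and $n_{r+1}+1$ are joined by a grim reaper wing of negative slope if $n_{r+1}-n_r$ is even. If $n_{r+1}-n_r$ is odd, they are joined by two planar wings and a lower sheet. There are no further wings.
\item Each plane $\{x=b\}$ with $a_1<b<a_\lambda$ meets $\Sigma$ transversally in a single curve.
\end{enumerate}
\end{thmB}

Multiplicity one is the hypothesis of \cite[Theorem E]{GMM2}, and we do not treat limits of higher multiplicity. The two theorems classify the asymptotic data. The surface itself is in general not determined by these data (Remark \ref{rem:moduli}).

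\subsection{Proof ideas}
For Theorem B, a barrier argument shows that only one piece of $\Sigma$ can cross a given wide gap. On a disk this restricts the order in which the sheets appear at infinity. A combinatorial argument then leaves a single arrangement of wings.

Existence is the harder part. Across consecutive narrow gaps the surface has to wind like a helicoid. In a compact approximating problem this helicoidal part may sit next to the boundary, and then it is lost in the limit. We need a way to select solutions in which it stays in the interior.

To do so we reflect Ilmanen's metric $e^z\delta$ in a horizontal plane, obtaining a smoothing of $e^{|z|}\delta$. The new metric has a symmetry which the translator equation lacks, the half turn about the $x$-axis. We use a boundary curve with this symmetry. A symmetric minimal disk contains the axis, and this keeps its helicoidal parts near $\{z=0\}$. The other disks come in pairs. Since the total number of disks is odd, an odd number of them have all their helicoidal parts far from the top and the bottom.

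We then deform the boundary, with one parameter for each pair of successive wide gaps, until no such disk can exist. Along the way there must be a disk on which all the junctions between successive wings occur at one prescribed intermediate height. Limits of these disks are the required translators.

\subsection{Geometric applications}
A lower sheet converges to the plane midway between the two sheets which it joins \cite{GMM2}. Theorem B therefore gives an explicit law relating the two ends of the flow.

\begin{corC}
In the setting of Theorem B, the forward limit of $\Sigma$ consists of the planes
\[
\Big\{x=\tfrac12\big(a_{n_r}+a_{n_{r+1}+1}\big)\Big\},\qquad 0\le r\le\mu,\quad n_{r+1}-n_r\ \text{odd},
\]
each with multiplicity one.
\end{corC}

Theorem A also determines the possible widths $a_\lambda-a_1$. In particular, the width of a translating disk does not bound its entropy.

\begin{corD}
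Translating disks of multiplicity one with entropy $\lambda\ge3$ and width $W$ exist exactly when $W>2\pi$, or $W=2\pi$ and $\lambda=3$.
\end{corD}

\subsection{Overview of earlier work}
Complete translating graphs over horizontal domains were classified by Hoffman, Ilmanen, Mart\'in and White \cite{HIMW}. Chini \cite{Chini} showed that a translating disk of entropy less than three is a plane, a grim reaper or a $\Delta$-wing. This was extended to finite genus in \cite{GMM2,GMM3}. A translating disk of entropy three which contains a vertical line is a pitchfork \cite{GMM1}.

Hoffman, Mart\'in and White constructed the pitchforks \cite{HMWs}, whose gaps are $(d,d)$, and the prongs \cite{HMWa}, whose gaps are $(\pi,d,\pi)$, in both cases with $d\ge\pi$. Their periodic translating helicoids \cite{HMWs} have infinite entropy, and their vertical lines are less than $\pi$ apart. They are the model for the narrow gaps here.

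For the curve shortening flow, Choi, Seo, Su and Zhao \cite{CSSZ} proved that the non-convex embedded ancient solutions of finite entropy are the graphical trombones of Angenent and You \cite{AY}. These are chains of grim reapers pointing in alternate directions, and they correspond to the case of Theorem B without narrow gaps. Narrow gaps have no counterpart for curves.

Our tools include the degree theory of Tomi--Tromba \cite{TT} and White \cite{W87,W89}, in the form given by Hoffman and White \cite{HW}, and Morse--Rad\'o theory \cite{MR}. Complete translators were obtained as limits of families of compact ones in \cite{HIMW,HMWa}.

\subsection{Outline of the paper}
Section \ref{sec:setup} collects the known results which we use. Section \ref{sec:structure} proves Theorem B. Section \ref{sec:plateau} sets up the compact problem and its estimates, and Section \ref{sec:limits} identifies limits of its solutions. Section \ref{sec:parity} contains the parity argument and the proof of Theorem A.

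\section{Geometric setup and preliminaries}\label{sec:setup}

\subsection{Sheets and wings}
The following statement summarizes results of \cite{GMM1} and \cite[Section 2, Theorems 6.1 and 7.3, Corollary 7.4, Propositions 4.9, 4.13, 4.17 and 7.5]{GMM2}. The uniformity in (d) is contained in Proposition 4.13 and the proof of Proposition 4.17 there.

\begin{thm}[Gama--Mart\'in--M\o ller]\label{thm:GMM}
Let $\Sigma\subset\{|x|\le D\}$ be a translating disk of entropy $\lambda$, and put $\theta=1/(2D)$. Outside a compact set, $\Sigma$ is covered by sheets, wings and lower sheets, with the following properties.
\begin{enumerate}[\upshape(a)]
\item For large $Z$, the part of $\Sigma$ over the wedge $\{z\ge Z,\ |y|\le\theta z\}$ consists of $\lambda$ ordered graphs $x=u_i(y,z)$, the \emph{sheets}. At infinity $\nabla u_i\to0$, and $u_i$ tends to a constant $a_i$, the \emph{level} of the sheet. Moreover $a_1=\inf_\Sigma x$ and $a_\lambda=\sup_\Sigma x$.
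\item The \emph{left} and \emph{right wings} are the components of $\Sigma\cap\{y\le-t\}$ and of $\Sigma\cap\{y\ge t\}$, for large $t$. Each sheet runs into one wing on each side. A \emph{planar wing} is a graph over a half-plane and receives one sheet. A \emph{grim reaper wing} receives two sheets $i<i'$ and is a bigraph over a region $\{z\ge f(|y|)\}$. We call the curve on which $z=f(|y|)$ its \emph{floor}. Its width $d=a_{i'}-a_i$ is at least $\pi$, and $f'$ tends to one of the numbers $\pm\sqrt{(d/\pi)^2-1}$, its \emph{slope}. Along the floor, the wing converges smoothly to a possibly tilted grim reaper asymptotic to $\{x=a_i\}$ and $\{x=a_{i'}\}$.
\item Take a divergent sequence in a grim reaper wing whose distance to the floor tends to infinity, or a divergent sequence in a planar wing with $z$ bounded below. Along it, $x$ accumulates only at the levels of the sheets of that wing.
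\item The left and right planar wings are joined in pairs by \emph{lower sheets}, which are graphs $x=u(y,z)$ over a lower half-plane. Suppose that the two wings receive the sheets $i\le i'$. As $z\to-\infty$, we have $u\to(a_i+a_{i'})/2$ locally uniformly in $y$, and $\dist(u,[a_i,a_{i'}])\to0$ uniformly in $y$.
\end{enumerate}
\end{thm}

The next statement combines \cite[Theorem 1]{Chini} with \cite[Theorem 5.6]{HMWa}. The latter applies by \cite[Theorem 8.4]{GMM2}.

\begin{thm}\label{thm:low}
For a translating disk the following are equivalent: $\lambda\le2$; the function $y$ has no critical point; the surface is a plane, a possibly tilted grim reaper, or a $\Delta$-wing.
\end{thm}

\subsection{The wing diagram}
Give sheet $i$ a left end $\sL_i$ and a right end $\sR_i$, and list the ends in the order
\begin{equation}\label{eq:list}
\sL_\lambda,\dots,\sL_1,\sR_1,\dots,\sR_\lambda .
\end{equation}
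Each grim reaper wing matches two ends on the same side. Each lower sheet matches a left end with a right end. We call the matched pairs \emph{arcs}.

\begin{lem}\label{lem:diagram}
Let $\Sigma$ be a translating disk with distinct levels.
\begin{enumerate}[\upshape(a)]
\item No two arcs interlace in \eqref{eq:list}. An arc joining the sheets $i$ and $i'$ is a grim reaper wing if $i-i'$ is odd, and a lower sheet if $i-i'$ is even.
\item The arcs link the sheets into a single cycle. This cycle is the cyclic order at infinity, in $\Sigma$, of the rays $\{y=0,\ z\ge Z\}$ of the sheets.
\item A grim reaper wing joining sheets $i$ and $i'>i+1$ has negative slope.
\end{enumerate}
\end{lem}

\begin{proof}
The boundary of a large tall box meets $\Sigma$ in disjoint closed curves. They cross the top along the sheets, and they follow the arcs along the sides and the bottom. Hence arcs do not interlace. Each arc then encloses an even number of ends, which gives (a). Each of the closed curves cuts off an unbounded component, and $\Sigma$ has one end. This gives (b).

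In (c), the wing of sheet $i+1$ on the same side lies inside the given wing. Its floor is higher. Its width is smaller, so its slope is smaller in absolute value. The outer slope must therefore be negative.
\end{proof}

\subsection{Barriers}
We work more generally with surfaces which are minimal for a metric $e^{V(z)}\delta$ with $|V'|\le1$. These satisfy $\vec H=V'\ee_3^\perp$, and $V=z$ gives translators \cite{Ilm}. Let $\nu$ be the unit normal and $\cL=\Delta_\Sigma+V'\langle\nabla z,\nabla\,\cdot\,\rangle$. For a function $f$ on $\R^3$,
\[
\cL f=\tr_\Sigma D^2f+V'\partial_zf .
\]
In particular
\begin{align}
&\cL x=\cL y=0,\qquad \cL(x^2+y^2-2z)\ge0,\label{eq:b1}\\
&\cL z=1,\qquad \cL e^{-z}\le0,\qquad \cL(y^2-2z)\le0&&\text{where }V'=1,\label{eq:b2}\\
&\cL(y^2-x^2-z^2)\le0&&\text{where }zV'\ge0.\label{eq:b3}
\end{align}
For a gap $j$ and $\kappa>0$ we also use
\[
g_\kappa(x)=-\kappa^{-1}\log\cos\kappa(x-m_j),\qquad g_\kappa''=\kappa(1+g_\kappa'^2).
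\]
Suppose that $\nu$ is parallel to $(\pm g_\kappa',v)$, where $v\in\R^2$ and $|v|^2=A>0$. Then
\begin{equation}\label{eq:g}
\tr_\Sigma D^2g_\kappa=\kappa\,\frac{(1+g_\kappa'^2)A}{A+g_\kappa'^2}\quad\text{lies between $\kappa$ and $\kappa A$.}
\end{equation}

\section{The structure of translating disks}\label{sec:structure}

In this section $\Sigma$ is as in Theorem B.

\subsection{Wide gaps}

\begin{prop}\label{prop:wide}
Let gap $j$ be wide. Then exactly one wing joins the sheets $j$ and $j+1$, and its slope is nonnegative. Exactly one component $U_j$ of $\Sigma\cap\{a_j<x<a_{j+1}\}$ meets the plane $\{x=m_j\}$.
\end{prop}

\begin{proof}
Theorem \ref{thm:GMM} and Lemma \ref{lem:diagram}(c) have the following consequence.
\begin{itemize}
\item[$(*)$] A divergent sequence in $\Sigma$, with $z$ bounded below and $x$ in a compact subset of gap $j$, stays at bounded distance from the floor of a wing of nonnegative slope joining the sheets $j$ and $j+1$.
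\end{itemize}
Let $U$ be a component which meets $\{x=m_j\}$. There is one, because $\Sigma$ is connected. We claim that $U\cap\{x=m_j\}$ contains a divergent sequence with $z$ bounded below.

Suppose not. Then $z$ attains a maximum $Z$ on this set, at a point $p$. Consider
\[
v=x-m_j+\arccos e^{Z-z}\qquad\text{on}\qquad E=U\cap\{z>Z,\ x<m_j\}.
\]
On $\partial E$ either $z=Z$ or $x=a_j\le m_j-\pi/2$, so $v\le0$ there. Along a divergent sequence in $E$ we have $x\to a_j$. Otherwise $(*)$, and the convergence of the wing to a grim reaper, would produce the sequence which we assumed not to exist. Hence a positive supremum of $v$ would be attained in $E$.

The level sets of $v$ are pieces of grim reapers, and $\Sigma$ is not a grim reaper. By the strong maximum principle, $v\le0$ on $E$. The same argument applies where $x>m_j$. So $U$ touches the grim reaper $\{z=Z-\log\cos(x-m_j)\}$ from below at $p$, which is again impossible. This proves the claim.

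By $(*)$, there is a wing of nonnegative slope joining the sheets $j$ and $j+1$. There is no second wing joining them, by Lemma \ref{lem:diagram}(b) and $\lambda\ge3$. Far out, the wing meets $\{x=m_j\}$ in a connected curve, and $U$ contains this curve. So $U$ is unique.
\end{proof}

\begin{lem}\label{lem:interlace}
Let $j<j'$ be wide gaps. Two sheets of index at most $j$ cannot alternate on the cycle with two sheets of index greater than $j'$.
\end{lem}

\begin{proof}
Every component of $\Sigma\cap\{x<m_j\}$ meets $U_j$. Hence $U_j\cup(\Sigma\cap\{x<m_j\})$ is connected, and so is $U_{j'}\cup(\Sigma\cap\{x>m_{j'}\})$. These two sets are disjoint. The first contains the rays of the sheets $i\le j$, and the second contains those of the sheets $i>j'$. Since $\Sigma$ is homeomorphic to a plane, the rays cannot alternate.
\end{proof}

\subsection{Determination of the diagram}
An arc \emph{crosses} gap $i$ if it joins a sheet of index at most $i$ to a sheet of index greater than $i$. The number $c_i$ of such arcs is positive and even, and $c_1=c_{\lambda-1}=2$.

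\begin{prop}\label{prop:two}
For every gap $i$ we have $c_i=2$.
\end{prop}

\begin{proof}
Suppose not, and let $i$ be the first gap with $c_i>2$. Exactly two ends $\mathsf E,\mathsf E'$ of the sheets $1,\dots,i-1$ belong to arcs crossing gap $i-1$. The other ends of these sheets are matched among themselves, and we delete them. This leaves the list
\[
\sL_\lambda,\dots,\sL_i,\mathsf E,\mathsf E',\sR_i,\dots,\sR_\lambda .
\]
The arcs of its four middle entries all cross gap $i$.

Call an arc \emph{innermost} if its ends are neighbors in this list. Every arc is innermost or encloses an innermost arc. No two of the middle entries are matched. So an innermost arc is the wing of a wide gap of index at least $i$. Let $j$ be the first such gap. By reflection we may assume that its wing is $\sL_{j+1}\sL_j$. Let $j'$ be the next wide gap, or put $j'=\lambda$ if there is none.

The sublist $\sL_j,\dots,\sR_j$ contains no innermost arc. Hence its $2w\ge4$ entries all belong to arcs crossing gap $j$, and $c_j=2w$.

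In the larger sublist $\sL_{j'},\dots,\sR_{j'}$ the only innermost arc is $\sL_{j+1}\sL_j$. Any arc within this sublist therefore has its ends placed symmetrically about that pair. For $j<q\le j'$, the entry symmetric to $\sR_q$ would be $\sL_{q+2w}$. So $\sR_q$ is matched with a sheet of index greater than $q$, whether or not its arc stays in the sublist. In particular $j'<\lambda$.

The sheets of index greater than $j$ form $w\ge2$ separate runs on the cycle. By the last paragraph, the largest index in each run is greater than $j'$. This contradicts Lemma \ref{lem:interlace}.
\end{proof}

\begin{proof}[Proof of Theorem B]
By Proposition \ref{prop:two}, exactly two ends of the sheets $1,\dots,i$ belong to arcs crossing gap $i$. For $1<i<\lambda$, one of them belongs to sheet $i$, and we call it \emph{new}. We call the other one \emph{old}. If $i<\lambda-1$, exactly one of the two is matched with sheet $i+1$.

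Thus sheet $2$ is matched with sheet $1$. By Lemma \ref{lem:diagram}(a) this arc is a grim reaper wing, so gap $1$ is wide. The same holds for gap $\lambda-1$. Now let $1<i<\lambda-1$, and suppose for instance that the new end is $\sR_i$.

If gap $i$ is wide, the wing given by Proposition \ref{prop:wide} must be $\sR_i\sR_{i+1}$. The next new end is $\sL_{i+1}$, and the old end does not change.

If gap $i$ is narrow, no arc joins the sheets $i$ and $i+1$. So the old end is matched with sheet $i+1$. It is not matched with $\sR_{i+1}$, since that arc would interlace with the arc of $\sR_i$. Hence the next new end is $\sR_{i+1}$, and $\sR_i$ becomes the old end.

The new end therefore changes side exactly at the wide gaps, which gives (i). The remaining arcs join sheet $n_r$ to sheet $n_{r+1}+1$, and Lemma \ref{lem:diagram} gives (ii).

For (iii), first let $b\notin\{a_i\}$, and take $Z$ so large that each sheet lies on one side of $\{x=b\}$. Let $E$ be a component of $\Sigma\cap\{x>b\}$. If $E$ contained no sheet, then $\psi=y^2-2z$ would be proper and bounded below on $\overline E$. By \eqref{eq:b1} and \eqref{eq:b2} we would get $x-b\le\eps(\psi-\inf_E\psi)$ on $E$ for all $\eps>0$, which is absurd.

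So every component contains a sheet. The sheets with $a_i>b$ form a single run on the cycle, by Proposition \ref{prop:two}. Neighbors in this run are connected within $\{x>b\}$, by Theorem \ref{thm:GMM}(b)--(d). Hence $\Sigma\cap\{x>b\}$ is connected. Taking increasing unions, we get this for all $b\in(a_1,a_\lambda)$. The same holds for $\Sigma\cap\{x<b\}$.

Near a critical point of $x$ at level $b$, these two sets would occupy at least four alternating sectors. That is impossible in a plane. By the maximum principle the level set contains no closed curve. Each of its components separates $\Sigma$, so there is only one.
\end{proof}

\section{A Plateau problem in the doubled Ilmanen metric}\label{sec:plateau}

From now on we fix $a_1<\dots<a_\lambda$, with $\lambda\ge3$ and both outer gaps wide. Let
\[
1=j_0<j_1<\dots<j_k=\lambda-1
\]
be the wide gaps. For $1\le c\le k$, \emph{cluster $c$} is the set of indices $\{j_{c-1}+1,\dots,j_c\}$. It is \emph{simple} if it has one element, and \emph{twisted} otherwise. The narrow gaps are the gaps inside the twisted clusters. Put $D=2\max|a_i|+4$ and $\theta=1/(2D)$.

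The construction depends on a large number $R$. For finite $R$ we replace each $a_i$ by $(1+1/R)a_i$, without changing notation. The wide gaps are then strictly wider than $\pi$, and the narrow gaps remain narrow. The given numbers are recovered as $R\to\infty$. Constants $C$ do not depend on $R$.

\subsection{The metric and the boundary curves}
Define the even smooth function $V$ by $V(0)=0$ and
\[
V'(z)=\tanh\big(\beta\tan\tfrac{\pi z}2\big)\quad(|z|<1),\qquad V'(z)=\pm1\quad(\pm z\ge1).
\]
It satisfies $V''\ge\beta(1-V'^2)$. The word \emph{minimal} will refer to the metric $e^V\delta$. Minimal surfaces are translators where $z\ge1$, and the half turn
\[
\rho(x,y,z)=(x,-y,-z)
\]
is an isometry. The large constants $\beta$ and $L$ will be chosen below in terms of $R$.

Let $N$ be a smooth convex body obtained by slightly rounding the edges of
\[
\big\{|z|\le R,\quad |y|\le L-x^2/D^2,\quad |x|\le D-z^2/R^2\big\},
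\]
keeping the symmetries in the coordinate planes. Its outer normal satisfies $V'\nu_3\ge0$, with strict inequality on the top and bottom faces, and the other faces are curved. We may therefore take $N$ strictly mean convex for $e^V\delta$. It contains no closed minimal surface, by \eqref{eq:b1}. We call the faces $|y|=L-x^2/D^2$ its \emph{sides}.

Given $\tau=(\tau_0,\dots,\tau_k)$ and $\tau'=(\tau'_0,\dots,\tau'_k)$, we build a curve $\Gamma(\tau,\tau')\subset\partial N$ from four kinds of pieces.
\begin{enumerate}[(1)]
\item \emph{Tips.} Top tip $r$ is the segment across gap $j_r$ at $(y,z)=(\tau_r,R)$. Bottom tip $r$ is the segment across gap $j_r$ at $(y,z)=(\tau_r',-R)$.
\item \emph{Lines.} Top line $i$ is a segment in $\{x=a_i,\ z=R\}$. If $a_i$ bounds two wide gaps, it joins their top tips. If $a_i$ bounds exactly one wide gap $j_r$, it runs from that tip to a side, in the direction $(-1)^r\ee_2$. Otherwise it runs from side to side. Bottom lines are defined in the same way, using the bottom tips and the direction $-(-1)^r\ee_2$.
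\item \emph{Connectors.} Let $i$ be a narrow gap in cluster $c$. On the side where $(-1)^{c-1}y>0$, join top line $i$ to bottom line $i+1$. On the other side, join bottom line $i$ to top line $i+1$. These paths are vertical for $|z|\ge1$ and slanted in between.
\item \emph{Closing arcs.} Top line $1$ and bottom line $1$ end on opposite sides. Continue both vertically to $z=0$, and join them along $\partial N\cap\{z=0\}$ through $(-D,0,0)$. Close up the two lines of index $\lambda$ through $(D,0,0)$ in the same way.
\end{enumerate}
The result is a Jordan curve. It consists of two \emph{chains} from $(-D,0,0)$ to $(D,0,0)$, on each of which $x$ is nondecreasing. Over a twisted cluster the chains form a rectangular double helix.

We round the corners continuously in $(\tau,\tau')$, keeping $x$ monotone on the chains and the number of intervals of monotonicity of $y$ bounded. We do this so that
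\begin{equation}\label{eq:sym}
\rho\,\Gamma(\tau,\tau')=\Gamma(-\tau',-\tau).
\end{equation}
Where $|z|\ge1$, the curve leaves the planes $\{x=a_i\}$ only along the rounded tips. On these, $y$ is within $2$ of $\tau_r$ or $\tau_r'$.

For the rest of this section, $\Sigma\subset N$ is an embedded minimal disk with boundary $\Gamma=\Gamma(\tau,\tau')$. Put
\[
\gamma_j=\Sigma\cap\{x=m_j\}.
\]
The curve $\Gamma$ crosses $\{x=m_j\}$ transversally at two points, and each component of $\Sigma\setminus\gamma_j$ meets $\Gamma$. By Rad\'o's argument, $\Sigma$ is transverse to the plane and $\gamma_j$ is a single arc. It depends continuously on $\Sigma$. We call $\gamma_j$ wide or narrow according to its gap.

\subsection{Location of the wide curves}

\begin{lem}\label{lem:confine}
\begin{enumerate}[\upshape(a)]
\item For each $T>0$ there is $\ell(T)$, independent of $R$, with the following property. If $p\in\gamma_{j_r}$ and $z(p)\ge\max(2,R-T)$, then $|y(p)-\tau_r|\le\ell(T)$. Moreover, $p$ is connected to top tip $r$ within $\Sigma\cap\{z\ge z(p)\}$.
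\item There are $\beta$ and $\ell_R\ge\ell(R)$, depending on $R$ but not on $L,\tau,\tau'$, such that on $\gamma_{j_r}$
\[
\min(\tau_r,\tau_r')-\ell_R\le y\le\max(\tau_r,\tau_r')+\ell_R .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Write $j=j_r$.

(a) Choose $\kappa<1$ with $g_\kappa(m_j\pm\pi/2)>T$, and put $u=z-g_\kappa-\eps(y-y(p))^2$. Let $E$ be the component of $\Sigma\cap\{u\ge z(p),\ |x-m_j|\le\pi/2\}$ which contains $p$. On $E$ we have
\[
z\ge z(p),\qquad |x-m_j|<\pi/2,\qquad \eps(y-y(p))^2\le T .
\]
At a critical point of $u|_\Sigma$ in $E$, \eqref{eq:g} gives $\cL u\ge1-\kappa(1+4\eps T)-2\eps$. This is positive for small $\eps=\eps(T)$. So the maximum of $u$ on $E$ lies on $\Gamma$, hence on the top tip. Both assertions follow.

(b) Put $\kappa=\pi/d_j<1$. Choose $s>0$ with $\kappa(1+s^2)<1$, and let $\beta\ge1+s^{-2}$. The function $u=V-g_\kappa\pm sy$ tends to $-\infty$ at the two ends of the gap. At a critical point of $u|_\Sigma$ we have $1-\nu_3^2\ge s^2/(1+s^2)$. By \eqref{eq:g},
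\[
\cL u\ge\frac{s^2}{1+s^2}V''+V'^2-\kappa(1+s^2)\ge1-\kappa(1+s^2)>0 .
\]
So $u$ attains its maximum on one of the two tips. Since $0\le V\le R$, any $\ell_R\ge2+R/s$ will do.
\end{proof}

We fix such $\beta$ and $\ell_R$.

\subsection{Slices}
We call $\Sigma$ \emph{low} if all its narrow curves lie in $\{|z|\le R/2\}$.

\begin{lem}\label{lem:slice}
There is $\ell_*$, depending on $R$ but not on $L,\tau,\tau'$, with the following property. Let $\Sigma$ be low. Then every interval of length $\ell_*$ in $[-L+2,L-2]$ contains a regular value $y_0$ of $y$ such that $\Sigma\cap\{y=y_0\}$ is a union of disjoint arcs, none of which joins the two top lines or the two bottom lines of a narrow gap.
\end{lem}

\begin{proof}
The planes $\{y=\text{const}\}$ are minimal. By Morse--Rad\'o theory, the number of interior critical points of $y$ is at most the number of local minima of $y|_\Gamma$, where an arc on which $y$ is constant counts once \cite[Theorem 4]{MR}, \cite[Remark 4.4]{HMWa}. Thus
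\begin{equation}\label{eq:crit}
y|_\Sigma\ \text{has at most $C$ interior critical points.}
\end{equation}
Given $\ell$, a long enough interval therefore contains an interval $[y_0-\ell,y_0+\ell]$ free of tips and critical values. Over it, $\Sigma$ is a union of strips.

Suppose that one strip $E$ is bounded by the top lines of a narrow gap $j$. By \eqref{eq:b1} and \eqref{eq:b3},
\[
\dist(x,[a_j,a_{j+1}])\le\frac{2D}{\ell^2}\big((y-y_0)^2+D^2+R^2-x^2-z^2\big)\quad\text{on }E .
\]
Fix $\kappa>1$ with $\kappa d_j<\pi$. For large $\ell$ we then have $0\le g_\kappa\le C$ on $E'=E\cap\{|y-y_0|\le\sqrt\ell\}$. Put
\[
u=g_\kappa-z-3R(y-y_0)^2/\ell .
\]
At a critical point, \eqref{eq:g} gives $\cL u\ge\kappa-1-6R/\ell>0$. On $\partial E'$ we have $u\le C-R$. Hence $z\ge R-C$ on $E\cap\{y=y_0\}$. This arc meets $\gamma_j$, so $\Sigma$ is not low. For bottom lines, apply $\rho$.
\end{proof}

We now fix
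\[
\Lambda=\ell_R+\ell_*+R,\qquad L=(2k+3)\Lambda+R^2,
\]
and consider only curves with $|\tau_r|,|\tau_r'|\le(2k+1)\Lambda$.

\begin{lem}\label{lem:side}
If $\Sigma$ is low, then $\dist(x,\{a_1,\dots,a_\lambda\})\le C/R$ on $\Sigma\cap\{|y|\ge L-3R,\ z\ge R/4\}$.
\end{lem}

\begin{proof}
We treat $y>0$. Take $y_0\in[(2k+2)\Lambda,(2k+3)\Lambda]$ as in Lemma \ref{lem:slice}. By Lemma \ref{lem:confine}(b), the slice meets no wide curve.

Between two successive planes $\{x=m_{j_r}\}$, the slice has equally many top and bottom endpoints, and each kind has consecutive indices. If an arc joined two top endpoints, an innermost such arc would join the top lines of a narrow gap. The same holds at the bottom. So the arcs join top to bottom in order, as the connectors do. Beyond each of the two outermost planes the slice has just two endpoints.

Hence each component $E$ of $\Sigma\cap\{y\ge y_0\}$ is bounded by one arc of the slice and one arc of $\Gamma$. Above $z=1$, the latter lies in a single plane $\{x=a_i\}$. By \eqref{eq:b1} and \eqref{eq:b2},
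\[
|x-a_i|\le2D\Big(e^{1-z}+\frac{L-y}{L-y_0}\Big)\quad\text{on }E\cap\{z\ge1\}.
\]
Since $L-y_0\ge R^2$, the lemma follows.
\end{proof}

\subsection{Area bounds}

\begin{lem}\label{lem:area}
If $z(p)\ge R/4$ and $1\le r^2\le R/8$, then $\area(\Sigma\cap B_r(p))\le Cr^2$.
\end{lem}

\begin{proof}
Translate so that $y(p)=0$, and let $\chi=1/\cosh(y/(8D^2R))$. For the vector field $W=\chi\cdot(D^{-2}x\ee_1+z\ee_3)$ we have
\[
\operatorname{div}_\Sigma W+\langle\vec H,W\rangle\ge\chi\Big(\nu_1^2+\nu_2^2+\frac{\nu_3^2}{D^2}-\frac{|\nu_1\nu_3|}D-\frac1{4D^2}\Big)\ge\frac{\chi}{4D^2}.
\]
The first variation formula gives the rough bound
\begin{equation}\label{eq:rough}
\int_\Sigma\chi\le CR\int_\Gamma\chi\le CR^2 .
\end{equation}

We improve it with Huisken's monotonicity formula \cite{Hui}, including boundary terms as in \cite{W21}. For $s\ge r^2$ and $X\in\Sigma$ put
\[
Y=X-p-(s-r^2)\ee_3,\qquad \Phi_s=\frac{e^{-|Y|^2/4s}}{4\pi s},\qquad w=\frac{\langle Y,\nu\rangle}{2s}.
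\]
With $\eta$ the outer conormal,
\[
\frac d{ds}\int_\Sigma\Phi_s=\int_\Sigma\Phi_s\,(w+\nu_3)(w+V'\nu_3)-\int_\Gamma\Phi_s\Big\langle\frac Y{2s}+\ee_3,\eta\Big\rangle .
\]
We integrate over $s\in[r^2,\infty)$, noting that $\int_\Sigma\Phi_s\to0$.

The product $(w+\nu_3)(w+V'\nu_3)$ is nonnegative where $z\ge1$, and it is at least $-1$ everywhere. Where $z\le1$ we have $|Y|^2\ge y^2+(s+R/9)^2$, so $\Phi_s\le e^{-R/18-s/8-|y|/4}$. By \eqref{eq:rough}, the first term contributes at least $-C$.

The curve $\Gamma$ consists of boundedly many horizontal and vertical segments, and of arcs of bounded total length. A vertical segment at distance $a$ from the vertical line through $p$ contributes at most
\[
\int_0^\infty\frac a{2s}(4\pi s)^{-1/2}e^{-a^2/4s}\,ds\le\frac12 .
\]
A horizontal segment, or an arc of unit length, contributes at most
\[
C\sup_{s_0\in\R}\int_1^\infty s^{-1/2}e^{-(s-s_0)^2/8s}\,ds\le C .
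\]
Hence $\int_\Sigma\Phi_{r^2}\le C$, which gives the bound.
\end{proof}

\subsection{Admissible disks}
The \emph{overlap} of cluster $c$ is $t_c=(-1)^{c-1}(\tau_c-\tau_{c-1})$. For each wide curve put
\[
\varphi_r=\max_{\gamma_{j_r}\cap\{z>R/2\}}\Big((-1)^ry+\frac\theta4\,s-\frac1s\Big),\qquad\text{where } s=z-\frac R2 .
\]
We define continuous functions of $\Sigma$ by
\[
f_c=\begin{cases}
R/2-\max\{z(p):p\text{ lies on a narrow curve of cluster }c\}&\text{if $c$ is twisted},\\
-\varphi_{c-1}-\varphi_c&\text{if $c$ is simple}.
\end{cases}
\]
We also put $f_0=R/2+\min z$, with the minimum taken over all narrow curves. If there are none, we put $f_0=1$.

\begin{dfn}
The disk $\Sigma$ is \emph{admissible} if $f_0,f_1,\dots,f_k\ge0$.
\end{dfn}

Thus $\Sigma$ is admissible when it is low and, above height $R/2$, the two wide curves next to each simple cluster are separated by a wedge. Precisely, for all $P\in\gamma_{j_{c-1}}$ and $Q\in\gamma_{j_c}$ above that height,
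\begin{equation}\label{eq:sep}
(-1)^{c-1}\big(y(Q)-y(P)\big)\ge\frac\theta4\big(s(P)+s(Q)\big)-\frac1{s(P)}-\frac1{s(Q)} .
\end{equation}
The equation $f_c=0$ will force the two wings next to cluster $c$ to meet at height $R/2+O(1)$. For a simple cluster, Lemma \ref{lem:confine}(a) and evaluation at the top tips give
\begin{equation}\label{eq:ft}
t_c-2\ell_R-\frac{\theta R}4\le f_c\le t_c-\frac{\theta R}4+5 .
\end{equation}
In particular $t_c\ge\theta R/4-5$ if $\Sigma$ is admissible. Both top lines of each gap $j_r$ then leave its tip in the direction $(-1)^r\ee_2$.

\section{Limits of admissible disks}\label{sec:limits}

In this section $\Sigma_n$ is a sequence of admissible disks with $R=R_n\to\infty$. We pass to subsequences freely. A sequence $p_n\in\Sigma_n$ is \emph{interior} if
\[
z(p_n)\ge R/2,\qquad R-z(p_n)\to\infty,\qquad |y(p_n)|\le L-2R .
\]
By Lemma \ref{lem:side}, the last condition is automatic for points of the curves $\gamma_j$. The \emph{limit at $p_n$} is the limit of $\Sigma_n-(0,y(p_n),z(p_n))$.

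\subsection{Compactness}

\begin{lem}\label{lem:compact}
In $\{z\ge R/3\}$, the curvature of $\Sigma_n$ is uniformly bounded at any fixed distance from the boundary. The limit at an interior sequence is a finite disjoint union of translating disks in $\{|x|\le D\}$. The convergence is smooth, possibly with multiplicity.
\end{lem}

\begin{proof}
This is the argument of \cite[Proposition 3.3 and Theorem 3.4]{HMWa}. By \eqref{eq:b1} and \eqref{eq:b2}, a Jordan curve of diameter $r$ in $\Sigma_n\cap\{z\ge1\}$ bounds a disk in $\Sigma_n$ of diameter at most $C(r+r^2)$. So the components of smooth limits, and of blow-up limits, are simply connected.

If the curvature bound failed, Lemma \ref{lem:area} and point picking would give a non-flat, properly embedded, simply connected minimal surface in Euclidean $\R^3$ with quadratic area growth. There is no such surface. Lemma \ref{lem:area} also shows that the limits have finite entropy, and hence finitely many components.
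\end{proof}

Put $m_0=-D$ and $m_\lambda=D$.

\begin{lem}\label{lem:top}
Let $|y_n|\le L-R$. Suppose that $|y_n-\tau_r|\to\infty$ for each wide gap $j_r\in\{i-1,i\}$. Let $E_n$ be the part of $\Sigma_n-(0,y_n,R)$ in the slab $\{m_{i-1}\le x\le m_i\}$. Then $x\to a_i$ locally uniformly on $E_n$, and in $\{z<0\}$ the limit has multiplicity at most one. If top line $i$ does not pass over $y_n$, then $E_n$ eventually avoids every compact set.
\end{lem}

\begin{proof}
Fix $\ell$, and let $Q=\{|y|\le\ell,\ -\ell\le z\le0\}$ in the translated coordinates. For large $n$, the surface misses the two boundary planes of the slab within $Q$. This follows from lowness and Lemma \ref{lem:confine}(a). The only part of $\Gamma$ which can lie in $E_n\cap Q$ is top line $i$. By \eqref{eq:b2},
\[
|x-a_i|\le2D\big(e^{-\ell-z}+(y^2-2z)/\ell^2\big)\quad\text{on }E_n\cap Q .
\]
As $\ell$ is arbitrary, $x\to a_i$. If top line $i$ is absent, the estimate holds with any other point of $[m_{i-1},m_i]$ in place of $a_i$. So the limit is then empty.

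Let $\sigma$ be the multiplicity. Let $\chi(y)$ be a cutoff equal to $1$ on $[-\ell,\ell]$ and supported in $[-\ell-1,\ell+1]$. Let $\zeta(z)$ increase from $0$ at $z=-2$ to $1$ at $z=-1$. We multiply $\Delta_\Sigma z=\nu_3^2\ge0$ by $\chi\zeta$ and integrate over $E_n$. With Lemma \ref{lem:area} this gives
\[
\int_{E_n}\chi\zeta'|\nabla z|^2\le2\ell+C .
\]
Hence $2\ell\sigma\le2\ell+C$ for all $\ell$, so $\sigma\le1$.
\end{proof}

\subsection{The sheets of a limit}
We next show that every sheet of a limit can be followed up to the boundary of $\Sigma_n$.

\begin{prop}\label{prop:sheets}
Let $M$ be the limit at an interior sequence $p_n$. Put $T_n=R-z(p_n)$, and use the translated coordinates in {\upshape(a)} and {\upshape(b)}.
\begin{enumerate}[\upshape(a)]
\item The levels of the sheets of $M$, counted with multiplicity, are distinct members of $\{a_1,\dots,a_\lambda\}$. From now on, sheet $i$ of $M$ means the sheet of level $a_i$.
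\item Suppose that sheet $i$ occurs in $M$, and let $\eps>0$. For large $n$, top line $i$ passes over the interval $|y|\le\theta T_n/2$. For either sign, the part of $\Sigma_n$ converging to sheet $i$ is joined to top line $i$ by a path in $\Sigma_n\cap\{|x-a_i|<\eps\}$ which stays at bounded distance from $\{y=\pm\theta z/4,\ z\ge0\}$.
\item No interior sequence of critical points of $y$ has $z-R/2\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
We first prove (a) and (b) under the following assumption.
\begin{itemize}
\item[$(\dagger)$] No interior sequence $q_n$ of critical points of $y$ has $z(q_n)-z(p_n)\to\infty$.
\end{itemize}

\emph{Step 1. The sheets extend almost to the top.}
Choose $Z$ so that all sheets of $M$ have gradient less than $1/2$ over $\{z\ge Z,\ |y|\le\theta z\}$. Let $h_n\le T_n-1$ be the largest number such that the corresponding graphs $u_n$ in $\Sigma_n$ extend over $\{Z\le z\le h_n,\ |y|\le\theta z\}$ with $|\nabla u_n|\le1$. Then $h_n\to\infty$.

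Suppose that $T_n-h_n\to\infty$. Then one of the graphs has $|\nabla u_n|=1$ at a point $q_n$ of its upper edge. The limit at $q_n$ has a non-flat component, which contains a graph over one of the sectors $\{z\le0,\ \pm y\le\theta z\}$. Grim reapers and $\Delta$-wings in $\{|x|\le D\}$ satisfy $z\ge-2D|y|/\pi-\text{const}$, so this component is neither. By Theorem \ref{thm:low}, it has a critical point of $y$.

This point is a limit of critical points on $\Sigma_n$ \cite[Theorem 4.2]{HMWa}. They form an interior sequence, because limits near the sides are flat by Lemma \ref{lem:side}. This contradicts $(\dagger)$. So $T_n-h_n$ is bounded.

\emph{Step 2. The values on the upper edge.}
Choose $y_n$ with $|y_n|\le\theta h_n/2$ whose distance to all top tips tends to infinity. By Lemma \ref{lem:top}, for each graph there is an $i$ such that $u_n(y_n,h_n)\to a_i$ and top line $i$ passes over $y_n$. Different graphs have different $i$.

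We claim that top line $i$ passes over all of $|y|\le3\theta h_n/4$. Otherwise it ends in this interval, at the tip of a wide gap $j\in\{i-1,i\}$. Follow the upper edge from $y_n$ towards this tip. By Lemma \ref{lem:confine}(a), $u_n$ stays in $(m_{i-1},m_i)$ until we are at bounded distance from the tip.

Now continue past the tip for a distance which tends slowly to infinity. Each of the gaps $j\pm1$, if it exists, is narrow or has its tip at distance at least $\theta R/4-5$. So $u_n$ stays in $(m_{j-1},m_{j+1})$. But neither top line $j$ nor top line $j+1$ passes over the point which we reach. This contradicts Lemma \ref{lem:top} and proves the claim.

It follows from Lemma \ref{lem:top} that $u_n(y,h_n)\to a_i$ uniformly for $|y|\le\theta h_n/2$.

\emph{Step 3. Comparison in a wedge.}
As in \cite[Lemma 4.6]{GMM2}, we use the exponentials
\[
w_\pm=\exp\Big(-\frac\theta4\Big(\frac\theta2(z-Z)\pm y\Big)\Big),\qquad\cL w_\pm\le0 .
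\]
On the triangle $\{|y|\le\theta(z-Z)/2,\ z\le h_n\}$, the maximum principle gives
\[
|u_n-a_i|\le o(1)+2D(w_++w_-).
\]
So the sheet has level $a_i$, which proves (a).

For (b), follow the graph along $y=\pm\theta z/4$, from a large fixed height up to a point $q$ at height $h_n$. The function $u=3z-(y-y(q))^2$ has $\cL u>0$. Hence the component of $\{u>u(q)-1\}$ which contains $q$ reaches $\Gamma$. This component has bounded diameter. By Lemma \ref{lem:top}, it lies in $\{|x-a_i|<\eps\}$ and meets $\Gamma$ in top line $i$.

\emph{Step 4. Proof of {\upshape(c)}.}
Suppose that (c) fails. By \eqref{eq:crit}, after passing to a subsequence we can choose a highest sequence $p_n$ violating (c). It satisfies $(\dagger)$, so (a) holds for it. The limit component containing the critical point has at least three sheets, by Theorem \ref{thm:low}.

Hence two consecutive curves $\gamma_j$ and $\gamma_{j+1}$ pass at bounded distance from $p_n$. Since $z(p_n)-R/2\to\infty$, both are wide, and this contradicts \eqref{eq:sep}. So (c) holds, and it implies $(\dagger)$ for every interior sequence.
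\end{proof}

\begin{prop}\label{prop:comp}
Let $M'$ be a non-flat component of the limit $M$ at an interior sequence. Then its sheets are $p,p+1,\dots,q$ for some $p<q$, and the gaps $p$ and $q-1$ are wide.
\end{prop}

\begin{proof}
First, if the gaps $i-1$ and $i$ are both narrow, then sheet $i$ occurs in $M$. Indeed, consider the part of $\Sigma_n$ with $m_{i-1}<x<m_i$ and $z\ge R/2+1$. Above its lowest level, it is bounded only by the arch formed by top line $i$ and its connectors. Its projection to the $(y,z)$-plane has odd degree under this arch. So $M$ has a sheet in this slab.

Next, let $i<i'$ be successive sheets of $M'$ with $a_{i'}-a_i\ge\pi$. We claim that $i'=i+1$. By Theorem B or Theorem \ref{thm:low}, the two sheets are joined by a wing of nonnegative slope. Suppose that $i'>i+1$.

If the slope is positive, the wing yields points of $\gamma_i$ and $\gamma_{i+1}$ which are at bounded distance from each other and arbitrarily far above height $R/2$. This contradicts admissibility. If the slope is zero, then $a_{i'}-a_i=\pi$ and the gaps in between are narrow. So sheet $i+1$ occurs in $M$. One of its wings is trapped inside the given wing. It is then a grim reaper wing of width less than $\pi$, which is impossible. This proves the claim.

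Let $p$ and $q$ be the first and last sheets of $M'$. By the claim and Theorem B or Theorem \ref{thm:low}, the gaps $p$ and $q-1$ are wide. By the claim again, $M'$ contains both sheets of every wide gap between $a_p$ and $a_q$.

The slabs of two non-flat components are therefore disjoint. Otherwise the first sheet of one of them would also belong to the other. A flat component cannot lie in the slab of $M'$ either. So every sheet of $M$ with level in $[a_p,a_q]$ belongs to $M'$. Together with the first paragraph, this accounts for all indices between $p$ and $q$.
\end{proof}

\subsection{The limit does not split}

\begin{lem}\label{lem:cut}
Let $j=j_r$. Let $p_n$ and $p_n'$ be interior sequences at height $R/2+O(1)$ with
\[
(-1)^r\big(y(p_n)-y(p_n')\big)\to+\infty .
\]
Suppose that a component of the limit at $p_n$ contains the sheets $j$ and $j+1$. Then any component of the limit at $p_n'$ which contains sheet $j$ or sheet $j+1$ lies in $\{a_j\le x\le a_{j+1}\}$.
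\end{lem}

\begin{proof}
Say $r$ is even, so that the top lines $j$ and $j+1$ run to the right from their tip. Fix $\eps>0$ and let $S=\{a_j-\eps\le x\le a_{j+1}+\eps\}$.

In the limit at $p_n$, a distant slice of a wing joins the two sheets within the interior of $S$. Transfer this path to $\Sigma_n$, and extend it to the top lines by the paths of Proposition \ref{prop:sheets}(b) which lean to the right. We obtain a cross-cut $\alpha_n\subset S$. Together with the arc of $\Gamma$ through the tip, it bounds a disk $E_n\subset\Sigma_n$. By the maximum principle, $E_n\subset S$.

Now join the given sheet of the limit at $p_n'$ to its top line, by the path which leans to the left. This path misses $\alpha_n$, and it ends between the tip and $\alpha_n$. So it lies in $E_n$. Since $\dist(p_n',\alpha_n)\to\infty$, the whole limit component lies in $S$. Finally let $\eps\to0$.
\end{proof}

\begin{prop}\label{prop:limit}
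\begin{enumerate}[\upshape(a)]
\item For large $R$, an admissible disk with $f_c=0$ for some $c\ge1$ has $t_c<2\Lambda$.
\item If $f_1=\dots=f_k=0$ on every $\Sigma_n$, then some limit is a translating disk whose sheets have the levels $a_1,\dots,a_\lambda$, each occurring once.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $f_c=0$ on every $\Sigma_n$. We claim that there is an interior sequence $p_n^c$ at height $R/2+O(1)$ whose limit has a component containing the sheets $j_{c-1},\dots,j_c+1$.

If $c$ is twisted, take a point at height $R/2$ on one of its narrow curves. The limit component through this point is not flat, by Proposition \ref{prop:sheets}(a). The claim then follows from Proposition \ref{prop:comp}.

Now let $c$ be simple. We first show that a point $q_n$ which realizes $\varphi_r$ lies at height $R/2+O(1)$. Two cases must be excluded.

Suppose that $R-z(q_n)$ is bounded. Then $\varphi_r\le(-1)^r\tau_r+\theta R/8+O(1)$, by Lemma \ref{lem:confine}(a). Take $P_n\in\gamma_{j_r}$ at height $3R/4$. Sheet $j_r$ occurs in the limit at $P_n$, by Proposition \ref{prop:comp}. Proposition \ref{prop:sheets}(b) then gives $(-1)^r(y(P_n)-\tau_r)\ge\theta R/8$. Hence
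\[
\varphi_r\ge(-1)^r\tau_r+\frac{\theta R}8+\frac{\theta R}{16}-1,
\]
a contradiction.

Suppose that $R-z(q_n)$ and $z(q_n)-R/2$ both tend to infinity. By Proposition \ref{prop:sheets}(c), Theorem \ref{thm:low} and Proposition \ref{prop:comp}, the limit component at $q_n$ is a grim reaper or a $\Delta$-wing over gap $j_r$. The function $(-1)^ry+\theta z/4$ attains a maximum on its central curve. This is impossible, because $|dz/dy|\le2D/\pi<4/\theta$ on that curve.

Let $q_n$ and $q_n'$ realize $\varphi_{c-1}$ and $\varphi_c$. Since $f_c=0$, the quantity $(-1)^{c-1}(y(q_n')-y(q_n))$ is bounded above. By Lemma \ref{lem:cut} with $r=c-1$, it is also bounded below. So the limit at $p_n^c=q_n$ has components crossing the gaps $j_{c-1}$ and $j_c$. Both contain sheet $j_c$, so they coincide. This proves the claim.

For (a), the claim shows that $\gamma_{j_{c-1}}$ and $\gamma_{j_c}$ pass at bounded distance from $p_n^c$. By Lemma \ref{lem:confine}(a), $t_c\le2\ell_R+O(1)<2\Lambda$ for large $n$. As the sequence was arbitrary, (a) follows.

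For (b), consider the components at $p_n^c$ and $p_n^{c+1}$. Both contain the sheets $j_c$ and $j_c+1$, and each has a further sheet. Lemma \ref{lem:cut}, applied in both orders, shows that $|y(p_n^c)-y(p_n^{c+1})|$ is bounded. So all these components belong to one limit. Successive ones share a sheet, and hence they all coincide. Proposition \ref{prop:sheets}(a) gives multiplicity one.
\end{proof}

\section{The parity argument and the proof of Theorem A}\label{sec:parity}

Fix a large $R$. For $t=(t_1,\dots,t_k)\in[-2\Lambda,2\Lambda]^k$, let $\Gamma_t=\Gamma(\tau,\tau')$, where
\[
\tau_0=-\Lambda,\qquad\tau_c=\tau_{c-1}+(-1)^{c-1}t_c,\qquad\tau_r'=(-1)^r\Lambda',\qquad\Lambda'=\max_r|\tau_r| .
\]
The overlaps of $\Gamma_t$ are the numbers $t_c$. By \eqref{eq:sym}, all overlaps of $\rho\Gamma_t$ equal $2\Lambda'\ge2\Lambda$. At the corner $t^*=(2\Lambda,\dots,2\Lambda)$ we have $\tau'=-\tau$, so $\Gamma_{t^*}$ is invariant under $\rho$.

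\subsection{The faces of the cube}

\begin{lem}\label{lem:faces}
Let $\Sigma$ be an admissible disk with boundary $\Gamma_t$. Then $f_0>0$. For each $c\ge1$ we have $t_c>-2\Lambda$, and $f_c>0$ if $t_c=2\Lambda$.
\end{lem}

\begin{proof}
The last assertion is Proposition \ref{prop:limit}(a). The disk $\rho\Sigma$ is low and its overlaps are at least $2\Lambda$. So it is admissible, by \eqref{eq:ft}. Proposition \ref{prop:limit}(a), applied to $\rho\Sigma$, gives $f_0(\Sigma)>0$.

Suppose that $t_c=-2\Lambda$. By \eqref{eq:ft}, the cluster $c=\{p,\dots,q\}$ is twisted. Say $c$ is odd; the other case is its mirror image. Then $\tau'_{c-1}=\Lambda'$ and $\tau_c'=-\Lambda'$. By Lemma \ref{lem:confine}(b),
\[
\gamma_{j_{c-1}}\subset\{y\ge\tau_{c-1}-\ell_R\},\qquad\gamma_{j_c}\subset\{y\le\tau_c+\ell_R\}.
\]
The interval between these two ranges has length $2\Lambda-2\ell_R>\ell_*$. Take a slice over it as in Lemma \ref{lem:slice}.

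Between the planes $\{x=m_{j_{c-1}}\}$ and $\{x=m_{j_c}\}$, the endpoints of the slice lie on the bottom lines $p,\dots,q$ and on the top lines $p+1,\dots,q-1$. No arc crosses these planes, so some arc joins two bottom lines. An innermost such arc joins the bottom lines of a narrow gap. This contradicts Lemma \ref{lem:slice}.
\end{proof}

\subsection{Symmetric disks}

\begin{lem}\label{lem:symm}
Every $\rho$-invariant embedded minimal disk $\Sigma\subset N$ with boundary $\Gamma_{t^*}$ is admissible.
\end{lem}

\begin{proof}
By \eqref{eq:ft} and the symmetry, it suffices to show that $z\le C$ on the narrow curves.

The involution $\rho|_\Sigma$ fixes the points $(\pm D,0,0)$ and exchanges the two chains. So it is a reflection of the disk. Its fixed arc lies on the $x$-axis and separates the chains.

Take a regular value $z_1\in[2,3]$ of $z$, and call the components of $\Gamma\cap\{z\ge z_1\}$ \emph{blocks}. The blocks are ordered by $x$ and separated by the narrow gaps. Successive blocks lie on different chains. Indeed, for a narrow gap $i$, top line $i$ is on the same chain as bottom line $i+1$, and $\rho$ maps the latter to top line $i+1$.

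Let $E$ be a component of $\Sigma\cap\{z\ge z_1\}$. It contains a block, by the maximum principle. All its blocks lie on one chain, because $E$ misses the axis. We claim that it contains only one.

Otherwise take two successive blocks of $E$. An odd number of blocks lie between them, and none of these belongs to $E$. None of them contains a tip: $E$ would meet the corresponding wide curve, and so would contain the tip by Lemma \ref{lem:confine}(a). Each of them is therefore an arch with a single top line, running from side to side. Some component $E'\ne E$ contains an odd number of these arches.

Join the two blocks of $E$ by a segment in the top face which crosses each intermediate arch once. Close it up by a path in $E$. The resulting loop has odd intersection number with $E'$. This is impossible, since $E'$ is properly embedded in the ball $N\cap\{z\ge z_1\}$. The claim follows.

Let $[a_p,a_q]$ be the range of $x$ on the block of $E$. By \eqref{eq:b2}, $\dist(x,[a_p,a_q])\le2De^{z_1-z}$ on $E$. The midpoint of a narrow gap $j$ is at distance at least $d_j/2$ from $[a_p,a_q]$. So $z\le C$ on $\gamma_j$.
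\end{proof}

\subsection{Counting disks}
We use the following theorem of White \cite{W87,W89}. For the Riemannian version, see \cite[Theorem 2.1 and its proof]{HW}.

\begin{thm}\label{thm:degree}
Let $N$ be a compact Riemannian $3$-ball with smooth, strictly mean convex boundary, containing no closed minimal surface. Let $\mathcal C$ be the manifold of embeddings $\mathbb S^1\to\partial N$ in a high H\"older class. The embedded minimal disks in $N$ with boundary parametrized by an element of $\mathcal C$ form a smooth Banach manifold $\mathcal M$. The boundary map $\Pi:\mathcal M\to\mathcal C$ is a proper smooth Fredholm map of index zero and odd degree.
\end{thm}

\begin{prop}\label{prop:exist}
For every large $R$, some $\Gamma_t$ bounds an admissible disk with $f_1=\dots=f_k=0$.
\end{prop}

\begin{proof}
\emph{Step 1. The count at the symmetric corner.}
Split the compact fiber $\Pi^{-1}(\Gamma_{t^*})$ into the set $\mathcal A$ of admissible disks and its complement $\mathcal B$. By Lemma \ref{lem:faces}, all of $f_0,\dots,f_k$ are positive on $\mathcal A$. So both sets are compact, and each has a local degree modulo $2$.

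By \eqref{eq:ft}, $\mathcal A$ consists exactly of the low disks. So both sets are invariant under $\rho$. By Lemma \ref{lem:symm}, $\rho$ acts freely on $\mathcal B$.

It follows that the degree of $\mathcal B$ is even. To see this, parametrize $\Gamma_{t^*}$ equivariantly and use the exponential chart of $\mathcal C$ at this curve, in which $\rho$ acts linearly. Choose a finite-dimensional invariant subspace $F$ transverse to $\Pi$ along $\mathcal B$. Near $\mathcal B$, the set $P=\Pi^{-1}(F)$ is a manifold of dimension $\dim F$ on which $\rho$ acts freely. The degree in question is that of $\Pi:P\to F$ at $0$. This equivariant map is a section of the vector bundle $(P\times F)/\rho\to P/\rho$. A generic perturbation of the section lifts to a map whose zeros are nondegenerate and come in pairs.

By Theorem \ref{thm:degree}, the degree of $\mathcal A$ is odd.

\emph{Step 2. Freeing the parameters one at a time.}
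Suppose that the proposition fails. The functions $f_c$ are defined and continuous near the disks under consideration, and $\Pi$ is proper. So this failure, Lemma \ref{lem:faces} and the result of Step 1 all persist under small perturbations of the family $\Gamma_t$ and of the functions $f_c$.

We may therefore assume that the family is smooth and transverse to $\Pi$ on every face of the cube. The pairs $(t,\Sigma)$ with $\partial\Sigma=\Gamma_t$ then form a compact $k$-manifold with corners. We may also assume that the $f_c$ are smooth and generic on it.

For $0\le l\le k$, let $N_l$ be the number of admissible pairs with
\[
f_1=\dots=f_l=0,\qquad t_{l+1}=\dots=t_k=2\Lambda .
\]
By Step 1, $N_0$ is odd. For $l\ge1$, consider the admissible pairs with
\[
f_1=\dots=f_{l-1}=0,\qquad t_{l+1}=\dots=t_k=2\Lambda .
\]
On this set, Lemma \ref{lem:faces} gives $f_0>0$ and $t_l>-2\Lambda$. It also gives $f_c>0$ for $c>l$, and $|t_c|<2\Lambda$ for $c<l$. So the set is a compact $1$-manifold. Its boundary consists of the $N_{l-1}$ points with $t_l=2\Lambda$ and the $N_l$ points with $f_l=0$.

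Hence every $N_l$ is odd. In particular $N_k\ne0$, a contradiction.
\end{proof}

\subsection{Proofs of Theorem A and the corollaries}

\begin{proof}[Proof of Theorem A]
For $\lambda=2$, the statement follows from Theorem \ref{thm:low} and the existence of grim reapers of every width at least $\pi$. Let $\lambda\ge3$. The condition is necessary by Theorem B.

Conversely, assume that it holds. Apply Proposition \ref{prop:exist} along a sequence $R_n\to\infty$. By Proposition \ref{prop:limit}(b), suitable translates of the resulting disks converge to a translating disk whose sheets have the levels $a_1,\dots,a_\lambda$, each occurring once. Its backward limit is the prescribed one.
\end{proof}

Corollary C follows from Theorem B(ii) and Theorem \ref{thm:GMM}(d). The listed planes are distinct, because both indices increase with $r$. Corollary D follows from Theorem A, since the width is $d_1+\dots+d_{\lambda-1}$.

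\begin{rem}\label{rem:moduli}
For each twisted cluster $c$ choose a constant $b_c\ge0$. Replace $R/2$ by $R/2+b_c$ in the upper and lower bounds imposed on its narrow curves. All the proofs above go through, since heights change only by bounded amounts. In the resulting translator, the maximal height of the narrow curves of cluster $c$ is $b_c$, up to a common additive constant. So if there are at least two twisted clusters, there is a continuum of non-congruent translating disks with the same backward limit.
\end{rem}

\end{document}
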